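\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{pro}[teo]{Proposition}
\newtheorem{con}[teo]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{rem}[teo]{Remark}
\newcommand{\K}{\mathbb K}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sub}[1]{\underline{#1}}
\newcommand{\kl}[1]{\underline{H}_{#1}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\id}{\operatorname{id}}
\numberwithin{equation}{section}

\begin{document}
\title{Counterexamples to Soergel's Conjecture\\ in Characteristic Zero}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Soergel conjectured that the indecomposable bimodules attached to a reflection faithful representation of a Coxeter group in characteristic zero categorify the Kazhdan-Lusztig basis. Elias and Williamson proved this for a particular real representation. We show that it is false in general. There is a counterexample of rank four defined over the integers. For a group of rank six the counterexamples are dense in an open set of representations, and for a group of rank ten they fill an open set.
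\end{abstract}

\section{Introduction}

Kazhdan and Lusztig \cite{kl} attached to every Coxeter system $(W,S)$ a basis $\{\kl{w}\}$ of its Hecke algebra $\mathcal H$, and with it a family of polynomials $h_{x,w}$. For an arbitrary Coxeter group, much of what is known about the coefficients of these KL-polynomials comes from Soergel's category of bimodules \cite{so}.

\medskip
The construction of that category starts from a \emph{reflection faithful} representation $V$ of $W$. This is a faithful representation in which the reflections of $W$, and no other elements, have a fixed space of codimension one. For every such $V$, Soergel proved that the indecomposable bimodules $B_w$ are indexed, up to shift, by $W$, and that a character map identifies the split Grothendieck group with $\mathcal H$. He conjectured \cite[Vermutung 1.13]{so} that, at least over $\mathbb C$,
\begin{equation}\label{intro conj}
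\ch(B_w)=\kl{w}\qquad\text{for all }w\in W .
\end{equation}
Elias and Williamson \cite{ew1} proved (\ref{intro conj}) for a real representation with Cartan matrix $(-2\cos(\pi/m_{st}))$, and deduced the positivity of KL-polynomials. Plaza \cite{pl} used (\ref{intro conj}) to identify the KL-polynomials with the graded decomposition numbers of a cellular algebra, and deduced their monotonicity.

\medskip
These applications need only one good representation, but the conjecture concerns all of them. The Hodge theory of \cite{ew1} depends on the signs of the Cartan matrix. This left open whether the signs belong to the proof or to the statement. Libedinsky \cite{li} showed that the conjecture passes between the geometric representation and Soergel's enlargement of it. For universal Coxeter groups, Elias and Libedinsky \cite{el} showed that it holds whenever certain quantum numbers are nonzero, which is automatic for faithful representations in characteristic zero. Equation (\ref{intro conj}) is known to fail in positive characteristic \cite{wi}, and for non-faithful realizations such as Elias's deformation of affine type $A$ at a root of unity \cite{e}. We know of no earlier counterexample that is reflection faithful and of characteristic zero.

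\medskip
In this paper, we disprove the conjecture. Let $W$ be generated by four involutions $s_1,s_2,t_1,t_2$, with the single further relation $s_1s_2=s_2s_1$. The Cartan matrix
\begin{equation}\label{intro matrix}
\begin{pmatrix}2&0&-6&-6\\0&2&-6&6\\-6&-6&2&-72\\-6&6&-72&2\end{pmatrix}
\end{equation}
defines a reflection faithful representation in which
\begin{equation}\label{intro counter}
\ch(B_{s_1s_2t_1t_2s_1s_2})=\kl{s_1s_2t_1t_2s_1s_2}+\kl{s_1s_2}
\end{equation}
(Theorem \ref{teo permanent}). One might hope to repair the conjecture by discarding finitely many hypersurfaces of Cartan matrices, by taking $V$ generic, or by asking for nonpositive off-diagonal entries. None of these repairs works. For a right-angled group of rank six, the counterexamples are dense in a nonempty open set of real Cartan matrices (Theorem \ref{teo dense}). For a group of rank ten, the conjecture fails on the whole of a nonempty open set, which contains symmetric matrices with nonpositive off-diagonal entries (Theorem \ref{teo open}). These results do not conflict with \cite{ew1}, and they leave its consequences for KL-polynomials intact.

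\medskip
The approach is as follows. For suitable expressions, a single scalar decides whether a certain summand splits off from a Soergel bimodule, and this scalar is computed by Demazure operators. We owe this idea to the work of Williamson \cite{wi} and He and Williamson \cite{hw} on torsion, where such scalars are reduced modulo a prime. We make them vanish in characteristic zero by varying the Cartan matrix. The point is that enough entries remain free to force reflection faithfulness by a ping-pong argument.

\medskip
The article is organized as follows. Section 2 recalls Hecke algebras and Soergel bimodules. Section 3 constructs reflection faithful representations. Section 4 gives a criterion for the failure of (\ref{intro conj}), and Section 5 applies it to the three families of examples.

\section{Soergel bimodules}

In this section, we fix notation and state the results that we quote. Throughout, $S$ is finite and $\K$ is $\R$ or $\mathbb C$.

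\subsection{Hecke algebras and KL-polynomials}

We use the normalization of \cite{so97}. Thus $\mathcal H$ has the standard basis $\{H_w\}$ over $\Z[v,v^{-1}]$, and $H_s^2=(v^{-1}-v)H_s+1$. The element $\kl{w}=\sum_x h_{x,w}H_x$ is the unique bar-invariant element of $H_w+\sum_x v\Z[v]H_x$. For an expression $\sub u=u_1\cdots u_k$, we put $\kl{\sub u}=\kl{u_1}\cdots\kl{u_k}$.

Let $I\subset S$ generate a finite group $W_I$, with longest element $w_I$. Then $\kl{w_I}=\sum_{g\in W_I}v^{l(w_I)-l(g)}H_g$. Let ${}^IW$ be the set of minimal representatives of $W_I\backslash W$, and put $M_y=\kl{w_I}H_y$ for $y\in{}^IW$. By \cite[Section 3]{so97}, for $u\in S$,
\begin{equation}\label{rules}
M_y\kl{u}=\begin{cases}
M_{yu}+vM_y,& yu\in{}^IW,\ yu>y;\\
M_{yu}+v^{-1}M_y,& yu\in{}^IW,\ yu<y;\\
(v+v^{-1})M_y,& yu\notin{}^IW.
\end{cases}
\end{equation}

\begin{defi}
A \emph{closed walk} along $\sub u$ is a sequence $e=y_0,y_1,\dots,y_k=e$ in ${}^IW$ with $y_j\in\{y_{j-1},y_{j-1}u_j\}$. Step $j$ \emph{moves} if $y_j\ne y_{j-1}$, and \emph{stays} otherwise. Its weight is the coefficient of $M_{y_j}$ in $M_{y_{j-1}}\kl{u_j}$. The weight of the walk is the product of the weights of its steps. We denote by $p_{\sub u}$ the sum of the weights of all closed walks.
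\end{defi}

Thus $p_{\sub u}$ is the coefficient of $M_e$ in $M_e\kl{\sub u}$. Consequently, for $g\in W_I$, the coefficient of $H_g$ in $\kl{w_I}\kl{\sub u}$ is $v^{l(w_I)-l(g)}p_{\sub u}$.

\subsection{The category of Soergel bimodules}

Let $V$ be a reflection faithful representation over $\K$. Let $R$ be the symmetric algebra of $V^*$, with $V^*$ in degree two. Each $s\in S$ acts on $V^*$ by $s(z)=z-\alpha_s^\vee(z)\alpha_s$, for a root $\alpha_s$ and a coroot $\alpha_s^\vee$. The Demazure operator and the Cartan matrix are
$$\partial_s(f)=\frac{f-s(f)}{\alpha_s},\qquad a_{st}=\alpha_s^\vee(\alpha_t)=\partial_s(\alpha_t).$$
If $m_{st}=2$, then $a_{st}=a_{ts}=0$, because $s$ and $t$ act as distinct commuting reflections.

Put $B_s=R\otimes_{R^s}R(1)$ and $BS(\sub u)=B_{u_1}\cdots B_{u_k}$, where juxtaposition means $\otimes_R$. Soergel bimodules are the sums of shifts of summands of the $BS(\sub u)$. They form a Krull-Schmidt category. For finite $W_I$, let $R^I$ be the ring of $W_I$-invariants, and put $B_I=R\otimes_{R^I}R(l(w_I))$.

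\begin{teo}[\cite{so}; for {\rm(c)} see also \cite{wi2}]\label{teo soergel}
Let $V$ be reflection faithful.
\begin{description}
\item[\rm(a)] There is a ring isomorphism $\ch$ from the split Grothendieck group to $\mathcal H$, with $\ch(R(1))=v$ and $\ch(B_s)=\kl{s}$. Up to shift, the indecomposable objects are the $B_w$, $w\in W$, and $B_w$ is a summand of $BS(\sub w)$ for every reduced expression $\sub w$ of $w$.
\item[\rm(b)] Suppose that $\ch(B)=\sum b_yH_y$ and $\ch(B')=\sum b'_yH_y$ are bar-invariant. Then the homomorphisms of all degrees from $B$ to $B'$ form a free $R$-module of graded rank $\sum_y b_yb'_y$.
\item[\rm(c)] $B_I\cong B_{w_I}$ and $\ch(B_I)=\kl{w_I}$.
\end{description}
\end{teo}

\begin{con}[Soergel]\label{conj}
For every reflection faithful $V$ and every $w\in W$, we have $\ch(B_w)=\kl{w}$.
\end{con}

\begin{teo}[\cite{ew1}]\label{teo ew}
There is a real reflection faithful representation $V_0$, with $a_{st}=-2\cos(\pi/m_{st})$, for which $\ch(B_w)=\kl{w}$ for all $w\in W$.
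\end{teo}

\section{Reflection faithful representations}

In this section, we give an open condition on a Cartan matrix that guarantees reflection faithfulness.

\medskip
A \emph{Cartan matrix} for $W$ is a matrix $A=(a_{st})$ over $\K$ such that
\begin{itemize}
\item $a_{ss}=2$;
\item $a_{st}=a_{ts}=0$ if $m_{st}=2$;
\item $a_{st}a_{ts}=4\cos^2(k\pi/m_{st})$, with $k$ prime to $m_{st}$, if $2<m_{st}<\infty$.
\end{itemize}
There is no condition when $m_{st}=\infty$. The group $W$ acts on $E_A=\bigoplus_{s}\K\alpha_s$ by $s(\alpha_t)=\alpha_t-a_{st}\alpha_s$. We denote the dual representation by $V_A$. The rank of $w-1$ is the same on $E_A$ and on $V_A$.

All our examples satisfy the following assumption.
\begin{quote}
$(*)$\quad $S=I\sqcup T$, where $W_I$ is finite and its irreducible components have rank at most two. Moreover, $m_{tt'}=\infty$ for distinct $t,t'\in T$, and $m_{st}\in\{2,\infty\}$ for $s\in I$, $t\in T$.
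\end{quote}
Put $J_t=\{s\in I\mid m_{st}=2\}$ and $\Sigma=\bigsqcup_{t\in T}W_I/W_{J_t}$. The group $W_{J_t}$ fixes $\alpha_t$ and $\alpha_t^\vee$. Hence, for $\sigma=(t,gW_{J_t})\in\Sigma$, we may define
$$t_\sigma=gtg^{-1},\qquad \beta_\sigma=g\alpha_t,\qquad \beta_\sigma^\vee=\alpha_t^\vee\circ g^{-1}.$$
Comparing presentations gives $W=W'\rtimes W_I$, where $W'$ is the free product of the groups $\langle t_\sigma\rangle\cong\Z/2$.

\begin{defi}
The matrix $A$ is \emph{large} if there are real numbers $0<L\le K$, with $L^2>8K$, such that $L\le|\beta_\tau^\vee(\beta_\sigma)|\le K$ for all $\sigma\ne\tau$ in $\Sigma$.
\end{defi}

This is an open condition. The numbers to be bounded are
\begin{equation}\label{pairings}
\alpha_{t'}^\vee(g\alpha_t),\qquad t,t'\in T,\quad g\in W_I,\quad\text{with } t\ne t'\text{ or }g\notin W_{J_t}.
\end{equation}
Suppose that $A$ depends on a parameter $\Lambda$, and that each of these numbers has the form $c\Lambda+O(1)$ with $c\ne0$. Then $A$ is large for all sufficiently big $\Lambda$.

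\begin{pro}\label{pro faithful}
Assume $(*)$. If $A$ is large, then $V_A$ is reflection faithful.
\end{pro}

\begin{proof}
The reflections of $W$ are conjugate to generators, so they act as reflections. We must show that $\operatorname{rank}(w-1)\ge2$ for every other $w\ne e$.

Suppose first that $w$ has finite order. By a theorem of Tits (see \cite[Section 12.3]{da}), we may assume that $w$ lies in a finite standard parabolic subgroup. By $(*)$, this subgroup is a product of groups of rank one or two. The span of its simple roots is the direct sum of a faithful reflection representation of each factor. There $w-1$ has rank at least two, unless $w$ is the identity or a reflection.

Now suppose that $w$ has infinite order. For $z\in E_A$, put $\|z\|=\max_\sigma|\beta_\sigma^\vee(z)|$. Say that $z$ is \emph{$\sigma$-dominant} if $\|z\|>0$ and $|\beta_\sigma^\vee(z)|\ge\frac{L}{2K}\|z\|$. Since $K\ge L>8$, the vector $\beta_\tau$ is $\sigma$-dominant for every $\sigma\neq\tau$.

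Let $z$ be $\sigma$-dominant, and put $c=|\beta_\sigma^\vee(z)|$. Then $\|z\|\le 2Kc/L\le Lc/4$. For $\tau\ne\sigma$, we have
$$\beta_\tau^\vee(t_\sigma z)=\beta_\tau^\vee(z)-\beta_\sigma^\vee(z)\,\beta_\tau^\vee(\beta_\sigma),$$
and therefore
$$\tfrac34Lc\le|\beta_\tau^\vee(t_\sigma z)|\le\tfrac54Kc .$$
Also $|\beta_\sigma^\vee(t_\sigma z)|=c$. It follows that $t_\sigma z$ is $\tau$-dominant for every $\tau\ne\sigma$, and that $\|t_\sigma z\|\ge3\|z\|$.

Some power of $w$ lies in $W'$. It is conjugate to an element $w'=t_{\sigma_k}\cdots t_{\sigma_1}$, where $k\ge2$, consecutive indices are distinct, and $\sigma_k\ne\sigma_1$. By the previous paragraph,
$$\|(w')^n\beta_{\sigma_k}\|\ge3^{kn}\|\beta_{\sigma_k}\|>0\qquad\text{for all }n\ge0 .$$
Hence $w'$, and so $w$, has an eigenvalue of absolute value greater than one. If $\operatorname{rank}(w-1)\le1$, however, the eigenvalues of $w$ are $1,\dots,1,\det w$, and $\det w=\pm1$. Thus $\operatorname{rank}(w-1)\geq 2$.
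\end{proof}

\section{Intersection numbers}

In this section, $V$ is any reflection faithful representation and $W_I$ is finite. We attach a scalar to certain expressions, and show that it detects the failure of Conjecture \ref{conj}.

\begin{defi}
An expression $\sub u=u_1\cdots u_k$ is \emph{balanced} if exactly half of its letters lie in $I$. For $u\in S$, define $D_u:R\to R$ by
$$D_u(f)=\partial_u(f)\quad\text{if }u\in I,\qquad\qquad D_u(f)=\alpha_uf\quad\text{if }u\notin I .$$
The \emph{intersection number} of a balanced expression is
$$F_{\sub u}=D_{u_k}\cdots D_{u_1}(1).$$
\end{defi}

The polynomial $F_{\sub u}$ has degree zero, so it lies in $\K$. Rescaling the roots multiplies it by a nonzero scalar. Each $D_u$ is $R^I$-linear. We may therefore compute $F_{\sub u}$ modulo the ideal generated by the $W_I$-invariants of positive degree. We write $\equiv$ for congruence modulo this ideal.

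The next lemma is a special case of the nil Hecke formula of \cite{hw}. We include a direct proof.

\begin{lem}\label{lem maps}
Let $\sub u$ be balanced. There are bimodule homomorphisms of degree zero
$$\iota:B_I\to B_I\,BS(\sub u),\qquad \pi:B_I\,BS(\sub u)\to B_I,$$
such that $\iota$ is injective, $\pi$ is surjective, and $\pi\iota=F_{\sub u}\id$.
\end{lem}

\begin{proof}
For $u\in S$, identify $B_IB_u$ with $B_I\otimes_{R^u}R(1)$. If $u\notin I$, consider the bimodule maps of degree $1$
$$\pi_u(b\otimes f)=bf,\qquad \iota_u(b)=\tfrac12(b\alpha_u\otimes1+b\otimes\alpha_u).$$
If $u\in I$, then $R^I\subset R^u$, and we have the bimodule maps of degree $-1$
$$\pi_u(f\otimes g\otimes h)=f\otimes\partial_u(g)h,\qquad \iota_u(f\otimes h)=f\otimes1\otimes h .$$
Let $\rho_f$ denote right multiplication by $f$ on $B_I$. In both cases, the formulas give
\begin{equation}\label{one step}
\pi_u\circ(\rho_f\otimes\id)\circ\iota_u=\rho_{D_u(f)} .
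\end{equation}

Each $\pi_u$ is surjective and each $\iota_u$ is injective. For $u\notin I$, this follows from $R=R^u\oplus R^u\alpha_u$. For $u\in I$, it follows from (\ref{one step}) with $f=\alpha_u/2$.

Starting from the identity of $B_I$, define
$$\pi^{(j)}=\pi_{u_j}\circ(\pi^{(j-1)}\otimes\id),\qquad \iota^{(j)}=(\iota^{(j-1)}\otimes\id)\circ\iota_{u_j}.$$
These maps are surjective and injective respectively, because $B_u$ is free as a left $R$-module. Since $\sub u$ is balanced, $\pi=\pi^{(k)}$ and $\iota=\iota^{(k)}$ have degree zero. Applying (\ref{one step}) repeatedly gives $\pi\iota=F_{\sub u}\id$.
\end{proof}

\begin{pro}\label{pro criterion}
Let $\sub u$ be balanced, and assume that $p_{\sub u}\in1+v\N[v]$.
\begin{description}
\item[\rm(a)] $B_I$ is a summand of $B_I\,BS(\sub u)$ if and only if $F_{\sub u}\ne0$.
\item[\rm(b)] If $F_{\sub u}$ is zero for $V$ and nonzero for $V_0$, then Conjecture \ref{conj} fails for $V$.
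\end{description}
\end{pro}

\begin{proof}
By Theorem \ref{teo soergel}, the homomorphisms between $B_I$ and $B_I\,BS(\sub u)$, in either direction, have graded rank
$$\sum_{g\in W_I}v^{2(l(w_I)-l(g))}\,p_{\sub u}\ \in\ 1+v\N[v].$$
Those of degree zero therefore form one-dimensional spaces, spanned by $\iota$ and by $\pi$. Part (a) now follows from Lemma \ref{lem maps}.

If the conjecture holds for a representation, then the multiplicity of $B_I$ in $B_I\,BS(\sub u)$ is the constant term of the coefficient of $\kl{w_I}$ in the KL-expansion of $\kl{w_I}\kl{\sub u}$. This number depends only on $W$, $I$ and $\sub u$. It is nonzero by (a) and Theorem \ref{teo ew}, applied to $V_0$. By (a), the multiplicity for $V$ is zero. This proves (b).
\end{proof}

\section{Counterexamples}

In this section, we prove the results announced in the introduction.

\subsection{Permanents}

For $n\ge2$, let $W_n$ be the Coxeter group with $I=\{s_1,\dots,s_n\}$ and $T=\{t_1,\dots,t_n\}$, in which the $s_i$ commute with each other and all other labels are $\infty$. It is the free product of $W_I\cong(\Z/2)^n$ and the groups $\langle t_j\rangle$. It satisfies $(*)$, with all $J_t$ empty.

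Put $P_{ij}=a_{s_it_j}$ and $x_i=\alpha_{s_i}/2$. Then $\partial_{s_i}(x_j)=\delta_{ij}$, and
\begin{equation}\label{boolean}
x_i^2\equiv0,\qquad \alpha_{t_j}\equiv\sum_iP_{ij}x_i .
\end{equation}

\begin{lem}\label{lem complete}
Every $n\times n$ matrix $P$ over $\K$ with nonzero entries comes from a large Cartan matrix for $W_n$. So does $P=\left(\begin{smallmatrix}-6&-6\\-6&6\end{smallmatrix}\right)$, by means of the matrix {\rm(\ref{intro matrix})}.
\end{lem}

\begin{proof}
If $g=\prod_{i\in X}s_i$, then
$$\alpha_{t_j}^\vee(g\alpha_{t_k})=a_{t_jt_k}-\sum_{i\in X}a_{t_js_i}P_{ik}.$$
Take $a_{t_js_i}=\Lambda/P_{ij}$, and $a_{t_jt_k}=-C\Lambda$ for $j\ne k$. The numbers (\ref{pairings}) are $2-|X|\Lambda$, with $X\ne\emptyset$, and $-\Lambda\big(C+\sum_{i\in X}P_{ik}/P_{ij}\big)$. Choose $C$ so that none of the latter vanishes, and then take $\Lambda$ sufficiently big.

For (\ref{intro matrix}), the numbers (\ref{pairings}) are $-34$, $-70$, $-36$, $-72$ and $-108$. Since $34^2=1156>864=8\cdot108$, this matrix is large.
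\end{proof}

\begin{teo}\label{teo permanent}
Let $V$ be a reflection faithful representation of $W_n$. Put $x=s_1\cdots s_n$ and $w=x\,t_1\cdots t_n\,x$. Then
$$\ch(B_w)=\begin{cases}\kl{w},&\text{if }\per P\ne0;\\ \kl{w}+\kl{x},&\text{if }\per P=0,\end{cases}$$
where $\per$ denotes the permanent. In particular, {\rm(\ref{intro counter})} holds, and Conjecture \ref{conj} is false over both $\R$ and $\mathbb C$.
\end{teo}

\begin{proof}
Let $\sub u=t_1\cdots t_ns_1\cdots s_n$ and $\sub w=s_1\cdots s_n\,\sub u$. The expression $\sub w$ is reduced. We have $BS(\sub w)\cong B_I\,BS(\sub u)$, since the two sides have the same character. By (\ref{boolean}),
$$F_{\sub u}=\partial_{s_n}\cdots\partial_{s_1}(\alpha_{t_1}\cdots\alpha_{t_n})=\per P .$$

For $X\subset\{1,\dots,n\}$, let $t_X$ be the increasing product of the $t_j$ with $j\in X$. As $W_n$ is a free product,
\begin{equation}\label{expansion}
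\kl{\sub w}=(1+v^2)^n\kl{x}+\sum_{X\ne\emptyset}\ \sum_{g,h\in W_I}v^{3n-|X|-l(g)-l(h)}H_{gt_Xh},
\end{equation}
and the elements $gt_Xh$ are distinct and lie outside $W_I$. Hence $\kl{\sub w}-\kl{x}$ is bar-invariant and belongs to $H_w+\sum_yv\Z[v]H_y$. That is,
$$\kl{\sub w}=\kl{w}+\kl{x}.$$

By (\ref{expansion}) and Theorem \ref{teo soergel}(b), the algebra of degree zero endomorphisms of $BS(\sub w)$ has dimension two. The endomorphism $\epsilon=\iota\pi$ is nonzero, because $\pi$ is surjective and $\iota$ is injective. It is not a scalar, because $BS(\sub w)\not\cong B_I$. Thus the algebra has basis $\{1,\epsilon\}$, and $\epsilon^2=(\per P)\,\epsilon$.

If $\per P\ne0$, the algebra is $\K\times\K$, and $BS(\sub w)\cong B_w\oplus B_x$. If $\per P=0$, the algebra is local, and $BS(\sub w)\cong B_w$. Taking characters proves the formula.

Finally, the matrix (\ref{intro matrix}) gives a reflection faithful representation, by Lemma \ref{lem complete} and Proposition \ref{pro faithful}. For it, $\per P=-36+36=0$.
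\end{proof}

\begin{rem}
In the example (\ref{intro matrix}), the identity of $BS(\sub w)$ is a primitive idempotent. The graded decomposition number $d_{\sub w}(x,w)$ of \cite{pl} is then the full graded dimension $(1+v^2)^2$ of the cell module, whereas $h_{x,w}=2v^2+v^4$. So the identification of the two in \cite{pl} requires a choice of representation, such as $V_0$. That choice suffices for the monotonicity theorem.
\end{rem}

\subsection{A dense set of counterexamples}

We now take $n=3$ and read subscripts modulo $3$. For $k\ge1$, consider the balanced expression
$$\sub u^k=t_0\,(t_1s_1)(t_2s_2)\cdots(t_ks_k)\,s_{k+1}.$$
It has two properties. Every occurrence of a letter of $T$, other than its first, is immediately preceded by a letter of $I$. Between two occurrences of the same letter of $T$, there are at least two different letters of $I$.

\begin{lem}\label{lem walks}
We have $p_{\sub u^k}\in1+v\N[v]$.
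\end{lem}

\begin{proof}
The constant walk has weight $(1+v^2)^{k+1}$. We show that the weight of any other closed walk is divisible by $v$.

Every $y\ne e$ in ${}^IW$ is uniquely of the form $y'tg$, with $t\in T$, $g\in W_I$ and lengths adding. Its right descents are the letters of $g$ if $g\ne e$, and $t$ if $g=e$. Call step $j$ of a closed walk
\begin{itemize}
\item \emph{bad} if $u_j\in T$ and $y_{j-1}u_j<y_{j-1}$;
\item \emph{good} if $u_j\in I$, $y_j\ne e$ and $y_ju_j>y_j$.
\end{itemize}

The group is right-angled and the walk is closed, so each generator makes as many upward moves as downward moves. It follows from (\ref{rules}) that the steps with $u_j\in T$ contribute $k+1-2\,\#\text{bad}$ to the lowest exponent of the weight. Those with $u_j\in I$ contribute $-(k+1)+2\,\#\text{good}$. We must therefore show that there are more good steps than bad ones.

If step $j$ is bad, then $y_{j-1}$ ends in $u_j$, so this letter has occurred before. Hence $u_{j-1}\in I$, and step $j-1$ is good. Thus every bad step is immediately preceded by a good one.

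A nonconstant walk leaves $e$ by a letter of $T$ and must undo this move, so it has a bad step. Let $j$ be the first bad step, and let $i<j$ be the last step before it that moves by a letter of $T$. Step $i$ moves upward, and the walk remains in $y_iW_I$ until step $j$. Since step $j$ is bad, $y_{j-1}=y_i$ and $u_j=u_i$. Two different letters of $I$ occur between positions $i$ and $j$. For each of them, its last occurrence in this range is a good step, because the walk has to be back at $y_i$ after step $j-1$. So at least two good steps come before the first bad step, and the lemma follows.
\end{proof}

\begin{teo}\label{teo dense}
There is a nonempty open set $\mathcal U$ of real Cartan matrices for $W_3$ such that $V_A$ is reflection faithful for every $A\in\mathcal U$, and Conjecture \ref{conj} fails for $V_A$ for a dense set of $A\in\mathcal U$.
\end{teo}

\begin{proof}
Apply to $1$ the operators of $\sub u^k$, up to and including $\partial_{s_k}$. By (\ref{boolean}), the result is congruent to $\xi_kx_{k+1}+\eta_kx_{k+2}$ for some scalars $\xi_k,\eta_k$, and $F_{\sub u^k}=\xi_k$. The same relations give
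$$\binom{\xi_1}{\eta_1}=\binom{P_{21}P_{10}+P_{11}P_{20}}{P_{31}P_{10}+P_{11}P_{30}}$$
and, for $k\geq 2$,
$$\binom{\xi_k}{\eta_k}=N_k\binom{\xi_{k-1}}{\eta_{k-1}},\qquad N_k=\begin{pmatrix}P_{k+1,k}&P_{k,k}\\P_{k+2,k}&0\end{pmatrix}.$$
For $V_0$, every $P_{ij}$ equals $-2$, so $\xi_k\ne0$ for all $k$. By Lemma \ref{lem walks} and Proposition \ref{pro criterion}, the conjecture fails for any reflection faithful representation in which some $\xi_k$ vanishes.

Put $N=N_1N_3N_2$, so that $\xi_{3m+1}$ is the first coordinate of $N^m\binom{\xi_1}{\eta_1}$. Consider the matrices $P$ with
$$(P_{k,k},\,P_{k+1,k},\,P_{k+2,k})=(-1,\,2\cos\theta,\,1)\qquad\text{for all }k.$$
For these, $N$ has eigenvalues $e^{\pm3i\theta}$. Take $\theta=\pi/4$, and use Lemma \ref{lem complete} to extend $P$ to a large real Cartan matrix. Let $\mathcal U$ be an open ball around it on which all matrices are large and $N$ has non-real eigenvalues. By Proposition \ref{pro faithful}, $V_A$ is reflection faithful on $\mathcal U$.

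Let $\mu$ be the eigenvalue of $N$ in the upper half-plane. The function $\arg\mu$ is real analytic on $\mathcal U$. It is not constant, as we see by varying $\theta$, so it is not constant on any ball. Diagonalizing $N$ gives
$$\xi_{3m+1}=\operatorname{Re}(c\,\mu^m)$$
for a continuous function $c:\mathcal U\to\mathbb C$ that does not depend on $m$.

Let $\mathcal B\subset\mathcal U$ be a closed ball of positive radius. If $c$ vanishes at a point of $\mathcal B$, so does $\xi_{3m+1}$. Otherwise $c$ has a continuous argument on $\mathcal B$. For sufficiently big $m$, the range of $\arg c+m\arg\mu$ on $\mathcal B$ is then an interval of length greater than $\pi$. So again $\xi_{3m+1}$ vanishes at a point of $\mathcal B$.
\end{proof}

\subsection{An open set of counterexamples}

Let $W$ be the Coxeter group with $I=\{r,s,r',s'\}$, $T=\{t_0,\dots,t_5\}$, and the following labels:
\begin{itemize}
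\item $m_{rs}=m_{r's'}=5$;
\item $m_{t_it_j}=\infty$ for $i\ne j$;
\item $m_{rt_i}=\infty$ for $i=0,1,2$, and $m_{r't_i}=\infty$ for $i=0,3,4,5$;
\item all other pairs of generators commute.
\end{itemize}
This group satisfies $(*)$. Consider the balanced expression
$$\sub u=t_1t_2t_3t_4t_5\;t_0\;r\,r'\;t_0\;s\,r\;s'\,r'\,s' .$$

\begin{lem}\label{lem ten walks}
We have $p_{\sub u}=(1+v^2)^7+v^2(1+v^2)^5$.
\end{lem}

\begin{proof}
For each $i$, the parity of the number of letters $t_i$ in a word depends only on the element of $W$ that it represents. A closed walk therefore stays at $t_1,\dots,t_5$, and moves at both occurrences of $t_0$ or at neither.

If it moves at neither, it is the constant walk, of weight $v^7(v+v^{-1})^7$. Suppose that it moves at both. After the second $t_0$, its position lies in $W_I\cap{}^IW=\{e\}$. Hence it stays at the letters $r,r'$ between the two occurrences of $t_0$. Each of these two steps has weight $v$, since $t_0r$ and $t_0r'$ lie in ${}^IW$ and are longer than $t_0$. This walk has weight $v^7(v+v^{-1})^5$.
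\end{proof}

Let $V$ be a reflection faithful representation of $W$. The element $rs$ has order five and determinant one, and $rs-1$ has rank at most two. Its eigenvalues are thus $\zeta,\zeta^{-1},1,\dots,1$, for a primitive fifth root of unity $\zeta$. Since $\operatorname{tr}(rs)=\dim V-4+a_{rs}a_{sr}$, we obtain
\begin{equation}\label{golden}
a_{rs}a_{sr}=2+\zeta+\zeta^{-1}=\frac{3\pm\sqrt5}{2}.
\end{equation}
The same holds for $r's'$. After rescaling $\alpha_s$ and $\alpha_{s'}$, we may assume that $a_{rs}=a_{sr}=-\kappa$ and $a_{r's'}=a_{s'r'}=-\kappa'$, with $\kappa,\kappa'>0$.

\begin{lem}\label{lem ten number}
Let $c$ be the product of the seven entries $a_{rt_i}$, $i=0,1,2$, and $a_{r't_i}$, $i=0,3,4,5$. Then
$$F_{\sub u}=c\,\kappa\,\kappa'^2(\kappa'^2-1)\,(\kappa^2+\kappa'^2-3).$$
\end{lem}

\begin{proof}
Let $\omega,\eta$ be the basis of the span of $\alpha_r,\alpha_s$ that is dual to $\alpha_r^\vee,\alpha_s^\vee$. Then $\alpha_r=2\omega-\kappa\eta$, and $\omega^2-\kappa\omega\eta+\eta^2$ is $W_I$-invariant. Therefore
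$$\omega+r(\omega)=\kappa\eta,\qquad \omega\,r(\omega)\equiv\eta^2 .$$
Define $[0]=0$, $[1]=1$ and $[k+1]=\kappa[k]-[k-1]$. As $\partial_r(\omega^k)=\sum_{i+j=k-1}\omega^i\,r(\omega)^j$, induction and symmetry give
\begin{equation}\label{dihedral}
\partial_r(\omega^k)\equiv[k]\,\eta^{k-1},\qquad \partial_s(\eta^k)\equiv[k]\,\omega^{k-1}.
\end{equation}
Define $\omega'$, $\eta'$ and $[k]'$ in the same way for $r',s'$. The operators of each dihedral factor are linear over the variables of the other.

We have $\alpha_{t_i}\equiv a_{rt_i}\omega+a_{r't_i}\omega'$. Hence $\alpha_{t_1}\cdots\alpha_{t_5}$ is congruent to a multiple of $\omega^2\omega'^3$. The expression $\sub u$ contains three letters from $\{r,s\}$ and four from $\{r',s'\}$. For degree reasons, one of the two factors $\alpha_{t_0}$ must then contribute $\omega$, and the other $\omega'$. This gives $F_{\sub u}=c\,(A_1A_2'+A_2A_1')$, where, by (\ref{dihedral}),
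\begin{align*}
A_1&=\partial_r\partial_s\partial_r(\omega^3)=[3][2],&
A_1'&=\partial_{s'}\partial_{r'}\partial_{s'}\partial_{r'}(\omega'^4)=[4]'[3]'[2]',\\
A_2&=\partial_r\partial_s\big(\omega\,\partial_r(\omega^2)\big)=[2],&
A_2'&=\partial_{s'}\partial_{r'}\partial_{s'}\big(\omega'\,\partial_{r'}(\omega'^3)\big)=[3]'([2]')^2 .
\end{align*}
Thus $F_{\sub u}=c\,[2][2]'[3]'\big([3][2]'+[4]'\big)$. Substituting $[2]=\kappa$, $[3]=\kappa^2-1$, $[4]=\kappa^3-2\kappa$ and their primed versions completes the proof.
\end{proof}

\begin{teo}\label{teo open}
Conjecture \ref{conj} fails for every reflection faithful representation of $W$ in which $rs$ and $r's'$ have different traces. The real Cartan matrices $A$ for which $V_A$ is such a representation contain a nonempty open set. This open set contains symmetric matrices whose off-diagonal entries are all nonpositive.
\end{teo}

\begin{proof}
If the traces differ, then (\ref{golden}) takes opposite signs for the two dihedral factors. So $\kappa^2+\kappa'^2=3$, and $F_{\sub u}=0$ by Lemma \ref{lem ten number}. For $V_0$, we have $c=(-2)^7$ and $\kappa^2=\kappa'^2=(3+\sqrt5)/2$, so $F_{\sub u}\ne0$. The first claim now follows from Lemma \ref{lem ten walks} and Proposition \ref{pro criterion}.

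For the other claims, consider the symmetric Cartan matrix with
$$a_{rs}=-2\cos(\pi/5),\qquad a_{r's'}=-2\cos(2\pi/5),\qquad a_{t_it_j}=-C\Lambda\quad(i\ne j),$$
and with $a_{ut}=-\sqrt\Lambda$ whenever $u\in I$, $t\in T$ and $m_{ut}=\infty$. It defines a $W$-invariant bilinear form on $E_A$, which is positive definite on the span $E_I$ of the roots of $I$.

The projection of $\alpha_t$ to $E_I$ is $-\sqrt\Lambda\,\lambda_t$, where $\lambda_t$ is $\omega$, $\omega'$ or $\omega+\omega'$. A nonzero vector in the plane of a dihedral group has a stabilizer of order at most two. Hence the stabilizer of $\lambda_t$ in $W_I$ is exactly $W_{J_t}$. The numbers (\ref{pairings}) are
$$a_{t't}+\Lambda\,(\lambda_{t'},\,g\lambda_t-\lambda_t).$$
If $t=t'$, the coefficient of $\Lambda$ is $-\frac12(g\lambda_t-\lambda_t,\,g\lambda_t-\lambda_t)$, which is nonzero for $g\notin W_{J_t}$. If $t\ne t'$, it is $-C+(\lambda_{t'},g\lambda_t-\lambda_t)$, which is nonzero once $C$ is sufficiently big.

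So $A$ is large for all sufficiently big $\Lambda$. Every nearby Cartan matrix is large as well, and has the same products $a_{rs}a_{sr}\ne a_{r's'}a_{s'r'}$. Proposition \ref{pro faithful} completes the proof.
\end{proof}

\begin{rem}
The KL-polynomials depend only on Bruhat intervals \cite{oa}. By the theorems above, the characters of the $B_w$ are not determined even by the Coxeter system, once $V$ ranges over the reflection faithful representations in characteristic zero. All our examples use labels $m_{st}=\infty$, and have rank at least four. We do not know whether Conjecture \ref{conj} can fail in rank three, or when all the $m_{st}$ are finite.
\end{rem}

\end{document}
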